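\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mot}{\mathop{\mathrm{motion}}}
\newcommand{\diam}{\mathop{\mathrm{diam}}}
\newcommand{\tr}{\mathop{\mathrm{tr}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[Small motion and cartesian decompositions]{Primitive coherent configurations of small motion and cartesian decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that one automorphism of small support forces a primitive coherent configuration to carry a cartesian decomposition. More precisely, a primitive coherent configuration on $n$ points, of any rank, is either a Cameron sandwich or has motion at least $n/(\log n)^{O(1)}$. This proves Babai's minimal degree conjecture up to a polylogarithmic factor.
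\end{abstract}
\maketitle

\section{Introduction}

Coherent configurations keep the counting properties of the orbitals of a permutation group and forget the group. A test of how much group theory survives is provided by the \emph{motion}, the least number of points moved by a non-identity automorphism. Using the Classification of Finite Simple Groups, Liebeck~\cite{L} showed that a primitive group of degree $n$ with a non-identity element moving fewer than $n/(9\log_2n)$ points acts in product action on tuples of subsets. Liebeck and Saxl~\cite{LS} raised the threshold to $n/3$. Babai conjectured that primitive coherent configurations behave in the same way: apart from the orbital configurations of these groups, their motion should be at least $cn$ for an absolute constant $c>0$ (see~\cite{E,K4}). Eberhard~\cite{E} found that the list of exceptions is too short, and enlarged it to the \emph{Cameron sandwiches} of Example~\ref{sandwich}.

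The conjecture was proved in rank $3$ by Babai~\cite{B14}, and in rank $4$ and for distance-regular graphs of bounded diameter by Kivva~\cite{K4,KJH}. For distance-regular graphs of arbitrary diameter, Pyber and Skresanov~\cite{PS} obtained the bound $cn/(\log n)^6$. The results for general configurations are much weaker. Babai~\cite{B81} bounded the motion from below by $(\sqrt n-1)/2$ in rank at least $3$, and Sun and Wilmes~\cite{SW} classified the configurations with more than $\exp(n^{1/3}(\log n)^{O(1)})$ automorphisms.

Here we obtain a nearly linear bound with no hypothesis beyond primitivity. We write $\diam(\X)$ for the largest diameter of a non-diagonal colour graph of $\X$, with directions ignored. Logarithms are natural.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. Let $\X$ be a primitive coherent configuration on $n\geq3$ points, and let $\ell=\min\{10\log n,\diam(\X)\}$. Then one of the following holds:
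\begin{itemize}
\item[(i)] $\X$ is a Cameron sandwich;
\item[(ii)] $\mot(\X)\geq cn/\ell^{80}$.
\end{itemize}
\end{theorem}

Thus the conjectured linear bound holds whenever the colour graphs have bounded diameter, however large the rank. In general we lose a power of $\log n$, and we do \emph{not} prove the linear bound. We have not tried to optimise the exponent $80$. When no colour covers almost all pairs, the loss is a single logarithm, and Example~\ref{hamming} shows that this is sharp up to a factor $\log\log n$.

\begin{theorem}\label{second}
If $\X$ is a primitive coherent configuration on $n\geq3$ points with largest valency $n_{\max}$, then $\mot(\X)\geq(n-n_{\max})/(6\log n)$.
\end{theorem}

Babai's bound~\cite{B81} has the rank in place of $6\log n$. Theorem~\ref{main} also gives part~(a) of~\cite[Conjecture~12.1]{B18}, with Eberhard's list of exceptions.

\begin{corollary}\label{thick}
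If $\X$ as above is not a Cameron sandwich and $\mathrm{Alt}(t)$ is a section of $\mathrm{Aut}(\X)$, then $t\leq(\log n)^{O(1)}$.
\end{corollary}

One step of our proof resembles an argument of Morris and Spiga~\cite[Lemma~5.1]{MS} about digraphs with a group preserving a cartesian decomposition. They find an automorphism that alters just one coordinate of a vertex. Since Hamming distance is invariant, a whole class of pairs must then be at Hamming distance $1$, and this leads to the identification of the graph. We have neither coordinates nor a transitive group. We construct the coordinates, show that an automorphism of small support usually alters just one of them, and use coherence in place of transitivity to spread this information. As in~\cite{MS}, the Classification is not used.

Several ingredients are borrowed. Distinguishing numbers come from~\cite{B81}. Passing from the support of an automorphism to an eigenvalue, and from there to cliques, follows~\cite{B14,K4,PS}. The clique construction is of the kind found in~\cite{M,SW}, and the entropy inequality in Lemma~\ref{entropy} is modelled on~\cite{BDKY}. Fusions of tensor powers of Johnson schemes, which appear in our last step, were studied in~\cite{EM}. What frees the argument from the rank is Proposition~\ref{gap}.

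\section{Notation and basic facts}

A (homogeneous) \emph{coherent configuration} $\X$ on a set $\Omega$ of size $n$ is a partition of $\Omega^2$ into \emph{colours} $R_j$ with three properties. The diagonal is a colour, the transpose of a colour is a colour, and the number of $z$ with $(x,z)\in R_i$ and $(z,y)\in R_j$ depends only on $i$, $j$ and the colour $c(x,y)$ of $(x,y)$. The number of colours is the \emph{rank}. Each $R_j$ is a digraph of constant in- and out-valency $n_j$, and $\X$ is \emph{primitive} if all the non-diagonal ones are connected (hence strongly connected). Automorphisms preserve every colour. If the only automorphism is the identity, we set $\mot(\X)=n$.

We call a function on $\Omega^2$ \emph{invariant} if it depends only on the colour. The real invariant matrices form an algebra $\A$, spanned by the adjacency matrices $A_j$ of the colours and containing $I$ and the all-ones matrix $J$. We write $\one_X$ for the characteristic vector of a set $X$, and $\one=\one_\Omega$. Matrices in $\A$ have constant diagonal and constant row and column sums. If $M\in\A$ is symmetric, then the orthogonal projection onto an eigenspace of $M$ in $\one^\perp$ is a polynomial in $M$ and $J$, so it lies in $\A$.

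\begin{remark}\label{transfer}{\rm
Any sum over $z\in\Omega$ whose terms depend only on $c(x,z)$ and $c(y,z)$ is an invariant function of $(x,y)$. It may therefore be computed on whichever pair of that colour is convenient.}
\end{remark}

From now on $\X$ is primitive, $n\geq 3$, and $g\neq1$ is an automorphism moving as few points as possible. Passing to a power, we assume that $G=\langle g\rangle$ has prime order $p$. Let $S$ be the set of points moved by $g$, let $\varepsilon=|S|/n$, and let
\[\mathcal P=\{(x,x^h):x\in S,\ 1\neq h\in G\}.\]
We denote by $\pi_j$ the proportion of the pairs in $\mathcal P$ that have colour $j$, and put
\[\Delta_j=I-\frac{A_j+A_j^T}{2n_j},\qquad \Delta=\sum_j\pi_j\Delta_j,\qquad q=\ell^2.\]
The eigenvalues of $\Delta_j$ lie in $[0,2]$.

\subsection{Structure of the paper}
Section~\ref{examples} describes the exceptions. In Section~\ref{secgap} we prove that $\Delta$ has a spectral gap, and deduce Theorem~\ref{second}. In Section~\ref{coords} we assume that $\varepsilon$ is small and construct coordinates and a Hamming distance $d_H$. Section~\ref{one} treats pairs at distance $1$ and identifies $\Omega$ as a cartesian product. Section~\ref{two} determines the remaining colours.

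\section{Examples of configurations with small motion}\label{examples}

\begin{example}[\textsc{Cameron sandwiches}]\label{sandwich}{\rm
Let $\Omega$ be the set of $b$-tuples of $k$-subsets of an $m$-set. For $x,y\in\Omega$, consider the vector $(|x_1\setminus y_1|,\ldots,|x_b\setminus y_b|)$. We call the multiset of its entries the \emph{shape} of $(x,y)$. A coherent configuration on $\Omega$ is a \emph{Cameron sandwich} if the vector determines the colour and the colour determines the shape. Then $\mathrm{Sym}(m)^b$ acts as a group of automorphisms, and a transposition in one factor moves at most $2kn/m$ points. Eberhard~\cite{E} constructs primitive sandwiches that are not the orbital configuration of any group.}
\end{example}

\begin{example}\label{hamming}{\rm
Take $k=1$ and $b=m\geq3$, and colour pairs by Hamming distance. This configuration is primitive, $n_{\max}\leq n/2$, and the motion is at most $2n/m\leq 2n\log\log n/\log n$. Examples of this kind were pointed out by Kivva~\cite[Proposition~5.7]{K18}.}
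\end{example}

\section{A spectral gap}\label{secgap}

For a positive semidefinite $F\in\A$, let $\rho_F(x,y)=F(x,x)-F(x,y)$. Let $\rho_j=\rho_j(F)$ be its value on $R_j$, and let $\langle\rho_F\rangle=\sum_j\pi_j\rho_j$ be its mean on $\mathcal P$. Let $\mathcal K$ be the compact convex set of those $F$ with $F\one=0$ and with diagonal entries $1$.

Let $F\in\mathcal K$ and let $u_x$ be row $x$ of $F^{1/2}$, so that $\|u_x-u_y\|^2=2\rho_F(x,y)$. Some entry of $F$ is negative. Joining the corresponding pair by a path of a non-diagonal colour $j$ and using the triangle inequality, we get
\begin{equation}\label{range}
n^{-2}\leq\diam(\X)^{-2}\leq\rho_j\leq2.
\end{equation}
Also $\rho_j=\tr(F\Delta_j)/n$. So, for weights $\omega_j\geq0$, the minimum of $\sum\omega_j\rho_j$ over $\mathcal K$ is the least eigenvalue $\lambda$ of $\Delta'=\sum\omega_j\Delta_j$ on $\one^\perp$. It is attained by a multiple of the corresponding projection, and every minimiser satisfies $\Delta'F=\lambda F$.

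\begin{lemma}\label{entropy}
Let $\nu_j>0$ be given whenever $\pi_j>0$. Suppose that $F$ minimises $\sum\pi_j\nu_j\rho_j$ over $\mathcal K$, with minimum $\lambda$. Then
\[\Big(\sum_j\pi_j\sqrt{\nu_j\rho_j}\Big)^2\leq6\lambda\langle\rho_F\rangle\log n.\]
\end{lemma}

\begin{proof}
Put $\Delta'=\sum\pi_j\nu_j\Delta_j$ and $H=H_t=\exp(-t\Delta')\in\A$. This matrix is symmetric and stochastic, and its entries are positive for $t>0$. For $(x,y)\in R_j$ let
\[\beta_j=\sum_z\big(\sqrt{H(x,z)}-\sqrt{H(y,z)}\big)^2.\]
The entropy $\eta(t)=-\frac1n\sum_{x,z}H(x,z)\log H(x,z)$ satisfies $\eta(0)=0$ and $\eta(t)\leq\log n$. Differentiating gives
\[\eta'(t)=\sum_j\frac{\pi_j\nu_j}{2nn_j}\sum_{(x,y)\in R_j}\sum_z\big(H(x,z)-H(y,z)\big)\log\frac{H(x,z)}{H(y,z)}\geq2\sum_j\pi_j\nu_j\beta_j,\]
because $(a-b)\log(a/b)\geq4(\sqrt a-\sqrt b)^2$. By the mean value theorem we may fix $t\in(0,1/(2\lambda))$ with $\sum\pi_j\nu_j\beta_j\leq\lambda\log n$.

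Let $w_x=u_x-\frac1p\sum_{h\in G}u_{x^h}$. As $\Delta'F=\lambda F$ and $G$ preserves $H$, we have $\sum_zH(x,z)w_z=e^{-\lambda t}w_x$. Moreover $w_x=0$ for $x\notin S$, and summing over the $G$-orbits gives
\[\sum_x\|w_x\|^2=\frac1p\sum_{(x,y)\in\mathcal P}\rho_F(x,y)\leq|S|\langle\rho_F\rangle.\]
Hence $f(x)=\sum_zH(x,z)\|w_z\|^2$ has mean at most $\langle\rho_F\rangle$ on $S$. If $(x,y)\in\mathcal P$ has colour $j$, then $w_x-w_y=u_x-u_y$, and the Cauchy--Schwarz inequality gives
\[2e^{-1}\rho_j\leq\Big\|\sum_z\big(H(x,z)-H(y,z)\big)w_z\Big\|^2\leq2\beta_j\big(f(x)+f(y)\big).\]
Multiply by $\nu_j$, take square roots, average over $\mathcal P$ and apply Cauchy--Schwarz again. The left-hand side in the statement is then at most $e\cdot\lambda\log n\cdot2\langle\rho_F\rangle$.
\end{proof}

\begin{proposition}\label{gap}
Let $F\in\A$ be positive semidefinite, and let $\bar\rho$ be the mean of $\rho_F$ on $\Omega^2$. Then
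\begin{itemize}
\item[(a)] $\langle\rho_F\rangle\geq\bar\rho/q$, and every eigenvalue of $\Delta$ on $\one^\perp$ is at least $1/q$;
\item[(b)] $\rho_F(x,y)\geq\bar\rho/(6\log n)$ for some $(x,y)\in\mathcal P$.
\end{itemize}
\end{proposition}

\begin{proof}
After subtracting a multiple of $J$ and rescaling, we may assume that $F\in\mathcal K$ and $\bar\rho=1$. The second assertion of~(a) follows from the first.

(a) By~\eqref{range} it suffices to show that $\langle\rho_F\rangle\geq1/(96\log^2n)$. Put $\tau=1/(384\log^3n)$, and let $E$ minimise $\Phi=\sum\pi_j(\rho_j+\tau\log\rho_j)$ over $\mathcal K$. As $\mathcal K$ is convex, $E$ also minimises the linearisation of $\Phi$ at $E$. So Lemma~\ref{entropy} applies to $E$, with $\nu_j=1+\tau/\rho_j(E)$ and $\lambda=\langle\rho_E\rangle+\tau$. Since $\nu_j\rho_j(E)\geq\tau$, it gives $\tau\leq6\lambda^2\log n$, that is, $\lambda\geq1/(48\log^2n)$. By~\eqref{range},
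\[\langle\rho_F\rangle+\tau\log2\geq\Phi(F)\geq\Phi(E)\geq\lambda-\tau-2\tau\log n.\]
Therefore $\langle\rho_F\rangle\geq\lambda-4\tau\log n\geq1/(96\log^2n)$.

(b) Let $E$ minimise $\sum\pi_j\rho_j^2$ instead. Now Lemma~\ref{entropy} applies with $\nu_j=\rho_j(E)$, and gives $\lambda\geq\langle\rho_E\rangle/(6\log n)$. As $\sum\pi_j\rho_j(E)\rho_j(F)\geq\lambda$, some $j$ with $\pi_j>0$ has $\rho_j(F)\geq1/(6\log n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{second}]
Take $F=\sum_jA_jA_j^T$. Then $\rho_F(x,y)$ is the number of $z$ with $c(x,z)\neq c(y,z)$. If $(x,y)\in\mathcal P$, every such $z$ lies in $S$, so $\rho_F(x,y)\leq|S|$. On the other hand $\bar\rho=n-\sum_jn_j^2/n\geq n-n_{\max}$. Now apply Proposition~\ref{gap}(b).
\end{proof}

\section{Recovering the coordinates}\label{coords}

Let $c_0>0$ be a sufficiently small absolute constant. For the rest of the proof of Theorem~\ref{main} we assume that
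\begin{equation}\label{hyp}
\varepsilon\leq\sigma^{10},\qquad\text{where }\sigma=c_0q^{-4},
\end{equation}
and we show that $\X$ is a Cameron sandwich. This proves the theorem with $c=c_0^{10}$. We use without comment that every fixed multiple of $\sigma q^4$ is as small as we wish.

Let $K=n-n_{\max}$. The preceding proof, with part~(a) of Proposition~\ref{gap} in place of~(b), gives $K\leq q\varepsilon n\leq\sigma^9n/2$. So there is a unique colour of valency $n_{\max}$, and it is symmetric. Call $x$ and $y$ \emph{adjacent} if $(x,y)$ has any other colour; in particular each point is adjacent to itself. Let $\Gamma(x)$ be the set of the $K$ points adjacent to $x$, and let $\lambda(x,y)=|\Gamma(x)\cap\Gamma(y)|$. On non-adjacent pairs $\lambda$ takes a single value $\mu$, and $\mu\leq K^2/(n-K)\leq\sigma^9K$.

\begin{lemma}\label{rowsum}
If a symmetric $M\in\A$ takes the value $a$ on non-adjacent pairs, then its eigenvalues on $\one^\perp$ have absolute value at most $\sum_{y\in\Gamma(x)}|M(x,y)-a|$.
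\end{lemma}

\begin{proof}
This is the absolute row sum of $M-aJ$, which agrees with $M$ on $\one^\perp$.
\end{proof}

Let $L$ be the largest size of a clique. A point outside a maximal clique is non-adjacent to one of its points, so it is adjacent to at most $\mu$ of them. In particular, distinct maximal cliques share at most $\mu$ points.

\begin{proposition}\label{cliques}
We have $L\geq K/(5q^2)$. There is a $G$-invariant family $V$ of maximal cliques, each of size at least $(1-\sigma)L$, such that the sets $\hat x=\{v\in V:x\in v\}$ have the following properties.
\begin{itemize}
\item[(a)] The matrix $P(x,y)=|\hat x\cap\hat y|$ lies in $\A$. Its diagonal entry $d$ satisfies $1\leq d\leq22q^2$, and the map $x\mapsto\hat x$ is injective.
\item[(b)] The non-zero eigenvalues of $P$ are at least $L/2$, and its eigenvalues on $\one^\perp$ are at most $(1+\sigma)L$.
\end{itemize}
\end{proposition}

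\begin{proof}
We proceed through four claims.

\smallskip\noindent\textsc{Claim 1. }The mean of $\lambda(x,y)$ over $y\in\Gamma(x)$ is at least $K/(4q^2)-\mu$.

\smallskip\noindent Let $A$ be the matrix of the adjacency relation. Then $\rho_{A^2}(x,y)=|\Gamma(x)\setminus\Gamma(y)|$, which has mean $K(1-K/n)$ on $\Omega^2$. For $(x,y)\in\mathcal P$ the set $\Gamma(x)\setminus\Gamma(y)$ lies in $S$. So Proposition~\ref{gap}(a) gives $\one_S^TA\one_S\geq|S|K(1-K/n)/q$. The component of $\one_S$ along $\one$ contributes only $\varepsilon K|S|$ to the left-hand side. Hence $A$ has an eigenvalue at least $K/(2q)$ on $\one^\perp$. Apply Lemma~\ref{rowsum} to $A^2$.~$_\blacksquare$

\smallskip\noindent\textsc{Claim 2. }Fix $x$. With at most $\sigma^3K$ exceptions, each $y\in\Gamma(x)$ lies with $x$ in a maximal clique of size at least $\lambda(x,y)-3\sigma^3K$.

\smallskip\noindent Each ordered non-adjacent pair in $\Gamma(x)$ has $\mu\leq\sigma^9K$ common neighbours. So, for all but $\sigma^3K$ points $y$, the set $B=\Gamma(x)\cap\Gamma(y)$ contains at most $\sigma^6K^2$ such pairs. We may assume that $|B|>3\sigma^3K$. Delete from $B$ the points with more than $\sigma^3K$ non-neighbours in $B$. At most $\sigma^3K$ points are deleted, and $x$ and $y$ are not among them. Any two remaining points have at least $|B|-2\sigma^3K>\mu$ common neighbours, so they are adjacent.~$_\blacksquare$

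\smallskip
Claims~1 and~2 give $L\geq K/(4q^2)-\mu-4\sigma^3K\geq K/(5q^2)$. No point lies in $s=\lceil21q^2\rceil$ maximal cliques of size at least $L/2$, since their union would have at least $sL/2-s^2\mu>K$ points.

\smallskip\noindent\textsc{Claim 3. }There is $L_0\in[(1-\sigma)L,L]$ such that, if $V$ is the family of maximal cliques of size at least $L_0$, then~(a) holds.

\smallskip\noindent By averaging over this interval, choose $L_0$ so that at most $3\sigma^2K^2/L$ points $y$ satisfy $L_0\leq\lambda(x,y)<L_0+3\sigma^3K$. This number does not depend on $x$. Put $\Gamma_0(x)=\{y:\lambda(x,y)\geq L_0\}$. The cliques in $\hat x$ lie in $\Gamma_0(x)$, and by Claim~2 they cover all but at most $\sigma^3K+3\sigma^2K^2/L\leq\sigma L$ of its points. Thus, for all $x$ and $y$, equal or not,
\[\big|\,|\Gamma_0(x)\cap\Gamma_0(y)|-P(x,y)L\,\big|\leq2\sigma L+22q^2\sigma L+(22q^2)^2\mu<L/2.\]
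As $|\Gamma_0(x)\cap\Gamma_0(y)|$ is invariant, so is the integer $P(x,y)$. The equivalence relation $\hat x=\hat y$ is therefore a union of colours. It contains no non-adjacent pair, so by primitivity it is the diagonal.~$_\blacksquare$

\smallskip\noindent\textsc{Claim 4. }Part~(b) holds.

\smallskip\noindent The eigenvalue of $P$ on $\one$ is $\sum_{v\in\hat x}|v|\geq L/2$. Let $\xi\neq0$ be an eigenvalue on $\one^\perp$, of multiplicity $r$ there. The projection onto its eigenspace has entries of absolute value at most $r/n$, so Lemma~\ref{rowsum} gives $r\geq n/(2K)$.

Let $N$ be the $V\times\Omega$ incidence matrix, so that $P=N^TN$. Write $NN^T=D+Y$, where $D$ is diagonal with entries $|v|\in[L_0,L]$. The squares of the entries of $Y$ sum to $\sum_{v\neq w}|v\cap w|^2\leq\mu nd^2$. Let $\delta$ be the distance from $\xi$ to $[L_0,L]$. Then $\|Yf\|=\|(\xi I-D)f\|\geq\delta$ for each of $r$ orthonormal $\xi$-eigenvectors $f$ of $NN^T$. Hence $\delta^2\leq2\mu Kd^2\leq\sigma^2L^2$.~$_\blacksquare$
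\end{proof}

We keep the notation $N$ and record that
\begin{equation}\label{sizes}
L|V|/2\leq nd\leq L|V|,\qquad|V|\geq\sigma^{-9},\qquad\mu\leq\sigma^8L.
\end{equation}

\begin{definition}{\rm
The elements of $\hat x$ are the \emph{coordinates} of $x$. The \emph{Hamming distance} is the invariant function $d_H(x,y)=d-|\hat x\cap\hat y|$. If $d_H(x,y)=1$, then $\hat y=\hat x-v+w$ for unique $v,w\in V$, and we say that $(x,y)$ \emph{exchanges $v$ for $w$}.}
\end{definition}

\section{The case $d_H(x,y)=1$}\label{one}

We first show that $g$ alters just one coordinate of almost every point that it moves. Let $U$ be the set of cliques in $V$ moved by $g$, and let $S_1=\{x:|\hat x\cap U|=1\}$. If $\hat x\cap U=\{v\}$ and $1\neq h\in G$, then $(x,x^h)$ exchanges $v$ for $v^h$. In particular $S_1\subseteq S$.

\begin{lemma}\label{single}
We have $|U|\leq3\varepsilon|V|$, $|S_1|\geq(1-4\sigma)L|U|$ and $|S\setminus S_1|\leq2\sigma|S|$.
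\end{lemma}

\begin{proof}
If $v\in U$, then the points of $v$ fixed by $g$ lie in $v\cap v^g$, so $|v\cap S|\geq L/3$. Thus $L|U|\leq3d\varepsilon n$, which gives the first bound.

Let $f=N^T\one_U$, so that $f(x)=|\hat x\cap U|$. By injectivity $f\geq1$ on $S$. The sum of $f$ lies between $(1-\sigma)L|U|$ and $L|U|$. The component $f_0$ of $f$ in $\one^\perp$ satisfies $\|f_0\|^2=\one_U^TNf_0\leq\sqrt{(1+\sigma)L|U|}\,\|f_0\|$, by Proposition~\ref{cliques}(b). Hence
\[\sum_xf(x)^2\leq(L|U|)^2/n+(1+\sigma)L|U|\leq(1+2\sigma)L|U|,\]
and $\sum_x f(x)(f(x)-1)\leq3\sigma L|U|$. Where $f\geq2$ we have $f(f-1)\geq f\geq 2$, and the other two bounds follow.
\end{proof}

Let $R$ be the union of the colours of the pairs $(x,x^h)$ with $x\in S_1$ and $1\neq h\in G$. This relation is symmetric and connected. Because $d_H$ is invariant, \emph{every} pair in $R$ is at Hamming distance $1$. Let $A_R$ be its adjacency matrix, $n_R\leq d|V|$ its valency, and $\mathcal L=n_RI-A_R$ its Laplacian.

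\begin{lemma}\label{Rgap}
Each colour $R_j\subseteq R$ has $n_j\geq n/(2L)$. The eigenvalues of $\mathcal L$ on $\one^\perp$ are at least $|V|/(8qd)$.
\end{lemma}

\begin{proof}
For non-adjacent $x$ and $z$, count the $y$ with $(x,y)\in R_j$ and $\hat y\cap\hat z\neq\emptyset$. By Remark~\ref{transfer} this number is constant. It is positive: if $(x,y)\in R_j$ exchanges $v$ for $w$, then the maximal clique $w$ contains a point $z$ not adjacent to $x$. So the $n-K$ points not adjacent to $x$ are covered by the at most $n_j$ cliques that $x$ can gain, and $n_jL\geq n/2$.

The colours outside $R$ have total weight $\pi_j$ at most $2\sigma$, and $\mathcal L=\sum_{R_j\subseteq R}n_j\Delta_j$. Hence $(2L/n)\mathcal L+4\sigma I-\Delta$ is positive semidefinite. By Proposition~\ref{gap}(a), the eigenvalues of $\mathcal L$ on $\one^\perp$ are at least $n/(4qL)$. Now use~\eqref{sizes}.
\end{proof}

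For distinct $v,w\in V$, let $t(v,w)\leq L$ be the number of pairs in $R$ exchanging $v$ for $w$, and let $s(v)=\sum_{w\neq v}t(v,w)$. Then
\[t(v,w)=t(w,v)=-\one_v^T\mathcal L\one_w,\qquad s(v)=\one_v^T\mathcal L\one_v.\]
We call $v$ and $w$ \emph{linked} if $t(v,w)>2\mu$. Two observations will be used repeatedly. First, each colour in $R$ is strongly connected, so for every $v$ it contains a pair exchanging $v$ for some other clique. Second, if $(x,y)$ exchanges $v$ for $w$, then
\begin{equation}\label{diff}
\one_v-\one_w=P(\one_{\{x\}}-\one_{\{y\}}).
\end{equation}

\begin{lemma}\label{degrees}
Any two values of $s$ differ by at most $\sigma^6L|V|$. Each $v\in V$ is linked to at least $|V|/(10d^2)$ cliques.
\end{lemma}

\begin{proof}
Fix a colour in $R$. Suppose that a pair of this colour exchanges $v$ for $w$, and put $\phi=\one_v-\one_w$. By~\eqref{diff} and Remark~\ref{transfer}, the sum of $(\mathcal L\phi)(z)$ over the $z$ with $\phi(z)=1$ does not depend on the pair. This sum equals $s(v)+t(v,w)-\one_{v\cap w}^T\mathcal L\phi$, so it differs from $s(v)$ by at most $L+2\mu d|V|\leq\sigma^7L|V|$. This proves the first assertion.

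The mean of $s$ is $nn_R/|V|$, which is at least $L|V|/(8d^2)$ by Lemma~\ref{Rgap} and~\eqref{sizes}. So $s(v)\geq L|V|/(9d^2)$ for all $v$. Cliques not linked to $v$ contribute at most $2\mu|V|$ to $s(v)$, and each of the others contributes at most $L$.
\end{proof}

Let $V_1,\ldots,V_b$ be the components of the graph on $V$ that joins $v$ to $w$ when $t(v,w)>0$. We call them \emph{classes}. As $R$ is connected, $k_a=|\hat x\cap V_a|\geq1$ does not depend on $x$. By Lemma~\ref{degrees} and~\eqref{sizes}, $m_a=|V_a|>10d^3$. Equation~\eqref{diff} shows that $|v|$ is constant on each class, since $P$ has constant column sums. Also, every vector in the kernel of $N^T$ is constant on each class.

\begin{lemma}\label{connected}
If $X\subseteq V$ and $|X|\leq d+1$, then the linked pairs form a connected graph on $V_a\setminus X$.
\end{lemma}

\begin{proof}
Suppose not, and let $W$ be a smallest component. Then $|V|/(11d^2)\leq|W|\leq m_a/2$. The vector $\psi=N^T\one_W$ satisfies
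\[\psi^T\mathcal L\psi=\sum_{v\in W,\,w\notin W}t(v,w)\leq2\mu|V|^2+(d+1)L|V|\leq\sigma^7L|V|^2.\]
By Lemma~\ref{Rgap}, its component $\psi_0$ in $\one^\perp$ has $\|\psi_0\|^2\leq8qd\sigma^7L|V|$.

Since $N^T\one_V=d\one$, we have $\psi_0=N^T\kappa$, where $\kappa$ is $\one_W$ minus a constant. The squared distance from $\kappa$ to the vectors constant on classes, and hence to $\ker N^T$, is at least $|W|/2$. So Proposition~\ref{cliques}(b) gives $\|\psi_0\|^2\geq L|W|/4\geq L|V|/(44d^2)$. The two estimates contradict each other, as $d\leq22q^2$.
\end{proof}

The next lemma says that $\A$ cannot tell the cliques in a class apart.

\begin{lemma}\label{key}
Let $v,w\in V_a$ be distinct, let $\phi=\one_v-\one_w$ and let $M\in\A$. Then
\begin{itemize}
\item[(a)] $M\phi$ vanishes outside $v\cup w$;
\item[(b)] $\one_u^TM\phi$ is the same for all $u\in V_a\setminus\{v,w\}$.
\end{itemize}
\end{lemma}

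\begin{proof}
(a) Let $x\notin v\cup w$. By Lemma~\ref{connected} with $X=\hat x$, we may assume that $v$ and $w$ are linked. The point $x$ is adjacent to at most $\mu$ points of each of $v$ and $w$. So some pair $(y,z)$ exchanging $v$ for $w$ has neither point adjacent to $x$. Then $c(x,y)=c(x,z)$, and by~\eqref{diff} we get $(M\phi)(x)=(MP)(x,y)-(MP)(x,z)=0$.

(b) By Lemma~\ref{connected} with $X=\{v,w\}$, it suffices to compare linked cliques $u$ and $u'$. As $|u\cap(v\cup w)|\leq2\mu$, some pair $(y,z)$ exchanging $u$ for $u'$ has $y\notin v\cup w$, and then also $z\notin v\cup w$. By~\eqref{diff} and~(a), $(\one_u-\one_{u'})^TM\phi=(PM\phi)(y)-(PM\phi)(z)=0$.
\end{proof}

\begin{lemma}\label{equal}
All the $m_a$ have a common value $m$, and all the $k_a$ have a common value $k$.
\end{lemma}

\begin{proof}
By Lemma~\ref{key}(b) with $M=I$, the difference $|u\cap v|-|u\cap w|$ is independent of $u\in V_a\setminus\{v,w\}$. Its sum over these $u$ is $(k_a-1)(|v|-|w|)=0$. So all pairs of distinct cliques in $V_a$ have intersections of the same size. Counting incidences gives
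\[\frac n{|v\setminus w|}=\frac{m_a(m_a-1)}{k_a(m_a-k_a)}=\frac{m_a+k_a-1}{k_a}+\frac{k_a-1}{m_a-k_a}.\]
By~\eqref{diff}, $|v\setminus w|$ is determined by the colour of a pair exchanging $v$ for $w$, and a single colour performs exchanges in every class. So the right-hand side is independent of $a$.

For two classes, the first summands are equal or differ by at least $1/d^2$, while the second summands lie in $[0,1/d^2)$. Hence each summand is independent of $a$. It follows that so are $(m_a-1)/k_a$ and $(k_a-1)/(m_a-1)$, and therefore so is their product $1-1/k_a$.
\end{proof}

Thus $d=bk$ and $|V|=bm$.

\begin{proposition}\label{product}
The map $x\mapsto(\hat x\cap V_1,\ldots,\hat x\cap V_b)$ is a bijection from $\Omega$ onto $\binom{V_1}k\times\cdots\times\binom{V_b}k$, and $R$ consists of all pairs at Hamming distance $1$.
\end{proposition}

\begin{proof}
Lemma~\ref{key}(b) with $M=\mathcal L$ shows that
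\[t(u,v)-t(u,w)=\frac{s(v)-s(w)}{m-2}\]
for distinct $u,v,w$ in one class. By Lemma~\ref{degrees} this is at most $\sigma L$ in absolute value. So any two values of $t$ within a class differ by at most $2\sigma L$.

Now $\sum_{v\in U}t(v,v^g)\geq|S_1|$, so by Lemma~\ref{single} some $v\in U$ has $t(v,v^g)\geq(1-4\sigma)L$. For this $v$ we get $s(v)\geq(1-6\sigma)L(m-1)$. By Lemma~\ref{degrees}, every $u\in V$ then has $s(u)\geq(1-7\sigma)Lm$. Summing over $u$ and using~\eqref{sizes}, we obtain
\[n_R\geq(1-7\sigma)dm>(d-1)(m-k).\]

Fix $x$. By Lemma~\ref{key}(a) with $M=A_R$, the number of $R$-neighbours of $x$ lying in $w$ is the same for all $w\in V_a\setminus\hat x$. Call it $e_a$; by injectivity $e_a\leq k$. Then $n_R=(m-k)\sum_ae_a$, so $\sum_ae_a\geq d$ and $e_a=k$ for all $a$. Thus every replacement of a coordinate of $x$ by a new clique of the same class gives an $R$-neighbour of $x$. As $x$ is arbitrary, both assertions follow.
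\end{proof}

\section{The case $d_H(x,y)\geq2$}\label{two}

We identify $\Omega$ with the product in Proposition~\ref{product}. It remains to check the two conditions of Example~\ref{sandwich}.

\begin{lemma}\label{neutral}
The colour of $(x,z)$ depends only on the set $\hat x\cap\hat z$.
\end{lemma}

\begin{proof}
Fix a colour $j$. Call $(x,y,z)$ \emph{bad} if $(x,y)\in R$, $d_H(x,z)=d_H(y,z)$ and $c(x,z)=j\neq c(y,z)$.

We first bound the number of bad triples on a given $(x,y)\in R$. By Remark~\ref{transfer} and the definition of $R$, we may assume that $y=x^h$ and $\hat x\cap U=\{v\}$. If $(x,y,z)$ is bad, then $h$ moves $z$, so $\hat z$ meets $U$. Also $\hat z\cap U\neq\{v\}$, for otherwise $d_H(y,z)>d_H(x,z)$. So $z$ lies in some $u\in U\setminus\hat x$. By Lemma~\ref{key}(a) with $M=A_j$, the number of $z\in u$ with $c(x,z)=j$ is the same for all $u\in V_a\setminus\hat x$, and hence is at most $kn_j/(m-k)$. As $|U|\leq3\varepsilon bm$, there are at most $6\varepsilon dn_j$ bad triples on $(x,y)$.

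The number of bad triples on a pair $(x,z)$ of colour $j$ is also constant. By double counting, it is at most $6\varepsilon dn_R\leq6\varepsilon d^2m<m/4$.

Now take any $x$ and $z$, and let $v\in V_a\cap(\hat x\setminus\hat z)$. Let $Y$ consist of $x$ and the points obtained from $x$ by replacing $v$ by a clique of $V_a\setminus(\hat x\cup\hat z)$. Then $|Y|>m/2$. Any two points of $Y$ form a pair in $R$ and are equidistant from $z$. So, for each $y\in Y$, more than half of the points $y'\in Y$ satisfy $c(y',z)=c(y,z)$. Therefore $c(\cdot,z)$ is constant on $Y$.

The same holds with the roles of $x$ and $z$ interchanged. As $m\geq5k$, replacements of these two kinds connect any two pairs with the same intersection.
\end{proof}

We write $\chi(T)$ for the colour of the pairs $(x,z)$ with $\hat x\cap\hat z=T$.

\begin{lemma}\label{vector}
The colour $\chi(T)$ depends only on $(|T\cap V_1|,\ldots,|T\cap V_b|)$.
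\end{lemma}

\begin{proof}
It suffices to show that $\chi(T+v)=\chi(T+w)$ when $v,w\in V_a\setminus T$ are distinct and $T+v$ is contained in some $\hat x$. Choose this $x$ with $w\notin\hat x$, and let $\hat x'=\hat x-v+w$. Choose $z$ with $\hat z\cap(\hat x+w)=T$. Then $c(x,z)=c(x',z)$.

Put $j=\chi(T+v)$, and count the $y$ with $(y,z)\in R$ and $c(x,y)=j$. Such a $y$ shares $|T|+1$ coordinates with $x$. So it is obtained from $z$ by replacing an element of $\hat z\setminus T$ by some $u\in\hat x\setminus T$ of the same class, and $\hat x\cap\hat y=T+u$. Writing $V(u)$ for the class of $u$, the count is
\[\sum_{u\in\hat x\setminus T,\ \chi(T+u)=j}\big(k-|T\cap V(u)|\big).\]
By coherence, the corresponding sum for $x'$ has the same value. The two sums can differ only in the terms for $v$ and $w$, and the term for $v$ is positive. Hence $\chi(T+w)=j$.
\end{proof}

\begin{lemma}\label{shape}
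The colour of $(x,z)$ determines its shape.
\end{lemma}

\begin{proof}
We regard the shape as a partition of the invariant number $r=d_H(x,z)$ and use induction on $r$, the case $r=0$ being trivial. Suppose that the shape has $e$ parts equal to $\delta\geq1$. Then exactly $e\delta^2$ of the $R$-neighbours $y$ of $x$ are such that the shape of $(y,z)$ is obtained by lowering a part $\delta$ by one. By induction and Remark~\ref{transfer}, $c(x,z)$ determines which partitions of $r-1$ arise and how often.

If at least two arise, then the shape of $(x,z)$ is the union of their Young diagrams. If only one arises, then all non-zero parts are equal to some $\delta$, and the count $r\delta$ determines $\delta$.
\end{proof}

Proposition~\ref{product} and Lemmas~\ref{neutral}--\ref{shape} show that, under~\eqref{hyp}, $\X$ is a Cameron sandwich. This completes the proof of Theorem~\ref{main}.

\begin{proof}[Proof of Corollary~\ref{thick}]
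We use a standard argument on element orders (compare~\cite{B14}). Assume that $t\geq9$, and let $\Pi$ be the product of the odd primes not exceeding $\sqrt t$. Then $\mathrm{Alt}(t)$ has an element of order $\Pi$, so some $h\in\mathrm{Aut}(\X)$ has order divisible by $\Pi$.

For each prime $r$ dividing $\Pi$, a power of $h$ of order $r$ moves only points on $h$-cycles of length divisible by $r$. So there are at least $\mot(\X)$ such points. Every cycle has length at most $n$, and therefore $\mot(\X)\log\Pi\leq n\log n$. By Chebyshev's estimate $\sqrt t=O(\log\Pi)$, and Theorem~\ref{main} gives $t=O((\log n)^{162})$.
\end{proof}

\end{document}
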